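\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\tX{\widetilde X}
\newcommand\tS{\widetilde S}
\newcommand\cN{\mathcal N}
\newcommand\cW{\mathcal W}
\newcommand\cB{\mathcal B}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Obs}{Obs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{assG}{Assumption G}
\newtheorem*{assP}{Assumption P}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Observability without symmetry in negative curvature]{Observability for Schr\"odinger Equations on Complete Negatively Curved Surfaces and Hyperbolic Manifolds}
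\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complete surface whose curvature is negatively pinched and has bounded derivatives. We prove that the Schr\"odinger equation on $X$ with a bounded potential is observable, in every time, from any set that contains a ball of radius $r$ within distance $R$ of each point. No symmetry and no lower bound on the injectivity radius are needed, and the cost in time $T\le1$ is at most $\exp(CT^{-1}\log(2/T))$. A special case is the conjecture of Fu, Gong and Wang on arbitrary covers of compact hyperbolic surfaces. The same result holds on complete hyperbolic manifolds of every dimension if each totally geodesic disc of radius $R$ contains the center of such a ball. The high-frequency estimate is proved with Gaussian beams and a uniqueness theorem for the Fourier transform.
\end{abstract}

\maketitle
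\tableofcontents

\section{Introduction}

Let $(X,g)$ be a complete connected Riemannian manifold with Laplace--Beltrami operator $\Delta$, and let $V\in L^\infty(X;\R)$. This article concerns the Cauchy problem
\begin{equation}\label{schr}
i\partial_tu+\Delta u-Vu=0\quad\text{in }(0,\infty)\times X,\qquad u|_{t=0}=u_0\in L^2(X).
\end{equation}

\begin{definition}
We call \eqref{schr} \emph{observable from a measurable set $S\subset X$ in time $T$} if there is a constant $C_T$ such that all solutions satisfy
\begin{equation}\label{obs}
\|u_0\|_{L^2(X)}^2\le C_T\int_0^T\|u(t)\|_{L^2(S)}^2\,dt.
\end{equation}
\end{definition}

By duality, \eqref{obs} amounts to exact controllability with controls in $L^2((0,T)\times S)$.

Fu, Gong and Wang \cite[Theorem 1.2]{FGW} proved \eqref{obs} when $X$ is a normal cover of a compact hyperbolic surface $M$, the deck group $\Gamma$ is virtually Abelian, and $S$ is the lift of a nonempty open set $\Omega\subset M$. Their constant depends on the largest dimension of an irreducible representation of $\Gamma$. They conjectured that \eqref{obs} holds on every cover, with a constant depending only on $M,\Omega,T$ \cite[Conjecture 1.7]{FGW}, and they expected their results to extend to variable curvature. We prove the conjecture, also in variable curvature, as part of a theorem in which there is no compact quotient and $S$ is not periodic.

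\subsection{Problem setting}
We write $\dim X=n+1$ and make two assumptions.

\begin{assG}
One of the following holds.
\begin{itemize}
\item[(i)] $n=1$, and the Gauss curvature satisfies $-\kappa_1^2\le K\le-\kappa_0^2$ and $|\nabla^kK|\le K_k$ for all $k\ge1$, where $0<\kappa_0\le\kappa_1$.
\item[(ii)] $n\ge2$, and the sectional curvature is $-1$. We then put $\kappa_0=\kappa_1=1$ and $K_k=0$.
\end{itemize}
\end{assG}

We denote the list $(n,\kappa_0,\kappa_1,K_1,K_2,\dots)$ by $\mathfrak g$. Fix $0<r\le1\le R$.

\begin{assP}
For every $x\in X$ and every two-dimensional subspace $\Pi\subset T_xX$, there is $v\in\Pi$ with $|v|\le R$ and $B(\exp_xv,r)\subset S$.
\end{assP}

With lines in place of planes, this would be the geometric control condition. On a surface, Assumption P only says that each point lies within distance $R$ of the center of an $r$-ball contained in $S$. The manifold may have cusps, funnels, arbitrarily short closed geodesics and infinite topology.

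\subsection{Main results}
The first result is a semiclassical control estimate.

\begin{theorem}\label{thm:hf}
Under Assumptions G and P there are $C,h_0>0$, depending only on $\mathfrak g,R,r$, such that for $0<h<h_0$ and all $u$ in the domain of $\Delta$,
\[
\|u\|_{L^2(X)}\le C\Big(\|u\|_{L^2(S)}+\frac{|\log h|}{h}\big\|(-h^2\Delta-I)u\big\|_{L^2(X)}\Big).
\]
\end{theorem}

It leads to observability with no further hypothesis.

\begin{theorem}\label{thm:obs}
Under Assumptions G and P there is $C>0$, depending only on $\mathfrak g,R,r$ and a bound for $\|V\|_{L^\infty}$, such that \eqref{obs} holds for all $0<T\le1$ with
\[
C_T=\exp\Big(\frac CT\log\frac2T\Big).
\]
In particular, \eqref{schr} is observable from $S$ in every time $T>0$.
\end{theorem}

\begin{corollary}\label{cor:covers}
Let $M$ be a compact connected manifold and let $\Omega\subset M$ be open and nonempty. Suppose that
\begin{itemize}
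\item[(a)] $M$ is a surface of negative curvature, or
\item[(b)] $M$ is hyperbolic, and $\Omega$ meets every compact immersed totally geodesic submanifold of dimension at least two.
\end{itemize}
Then Theorem \ref{thm:obs} holds on every Riemannian cover $\pi:X\to M$ with $S=\pi^{-1}(\Omega)$, and $C$ depends only on $M$, $\Omega$ and a bound for $\|V\|_{L^\infty(X)}$.
\end{corollary}

Case (a) with $K=-1$ and $V=0$ is the conjecture of \cite{FGW}, including the uniformity of the constant. On surfaces the density hypothesis is sharp, in the following sense.

\begin{corollary}\label{cor:char}
Let $X$ satisfy Assumption G(i), and let $S$ be the $r$-neighborhood of a nonempty set $A\subset X$. The following are equivalent: \eqref{schr} is observable from $S$ in some time; it is observable from $S$ in every time; $\sup_{x\in X}d(x,A)<\infty$.
\end{corollary}

We now describe the proof. The norm of an approximate eigenfunction is controlled by its coefficients against wave packets of size $h^{1/2}$. Follow such a packet along the geodesic flow until its width is of order one. If its transversal profile is supported in one of a family of balls, it ends up inside $S$. Assumption P provides such a ball on every ray and at every dyadic scale. The same holds backward in time, and the two profiles are related by the Fourier transform.

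A tempered distribution cannot vanish on one such family while its Fourier transform vanishes on another, unless it is zero. By the Hahn--Banach theorem, every packet is therefore a finite sum of packets that reach $S$ in the future or in the past, up to a small error. All constructions take place on the universal cover and are integrated over the unit tangent bundle of $X$, so the topology of $X$ plays no role. Low frequencies are then added by a spectral inequality and a filter in time.

\begin{remark}
\begin{itemize}
\item[(a)] The exponent in $C_T$ is optimal up to the logarithm. If $X$ is compact and $S$ is open and not dense, then $C_T\ge e^{c/T}$ for $V=0$ and small $T$ \cite{Miller}.
\item[(b)] The constants are uniform, but the proof does not compute them.
\item[(c)] For $n\ge2$, Assumption P is stronger than the density of $r$-balls, and we do not know whether the latter suffices. We do not treat sets without interior, or the microlocal and bundle-valued observations of \cite{FGW}.
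\end{itemize}
\end{remark}

\subsection{Comments on history}
On compact manifolds, the geometric control condition implies \eqref{obs} by a theorem of Lebeau \cite{Lebeau}. Anantharaman and Rivi\`ere \cite{AR} weakened it in negative curvature. Dyatlov and Jin \cite{DJ} proved Theorem \ref{thm:hf} for compact hyperbolic surfaces, using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}, and Jin \cite{Jin} deduced observability. Dyatlov, Jin and Nonnenmacher \cite{DJN} treated compact Anosov surfaces. Wu, Zhang and Zhou \cite{WZZ} allow potentials in $L^q$, $q>2$, on compact hyperbolic surfaces. In higher dimensions, Kim and Miller \cite{KM} used Cohen's uncertainty principle \cite{Cohen} to show that the support of a semiclassical measure on a compact hyperbolic manifold contains the cosphere bundle of a compact immersed totally geodesic submanifold of dimension at least two. Theirs is the closest result to Corollary \ref{cor:covers}(b).

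In $\R^d$, periodic sets were treated by Bloch theory in \cite{Wunsch,Taufer}. Green and Kleinhenz \cite{GK} obtain some non-periodic sets. They ask whether every bounded, uniformly continuous and relatively dense weight observes the equation, and Corollary \ref{cor:char} answers the analogous question on negatively curved surfaces. In the non-compact hyperbolic setting the closest work is \cite{FGW}, where Theorem \ref{thm:hf} is proved for periodic sets on all covers of compact hyperbolic surfaces. For the conjecture alone, that estimate and Section \ref{sec:obs} below would suffice. The main new step here is Theorem \ref{thm:hf}.

Several of the ideas we use are due to others. Playing holes in the stable and unstable directions against each other is the strategy of \cite{DJ}, and a propagation time that depends on the trajectory appears in \cite{DJN}. The link with unique continuation is from \cite{BD}. Holes on every line, and their relation to geodesic planes, are from \cite{Cohen,KM}. Wave packets and Gaussian beams are classical \cite{CF,Ralston}. Lemma \ref{lem:unique} is a case of Beurling's gap theorem when $n=1$ \cite{Koosis}, and its proof adapts that of the microlocal Holmgren theorem of H\"ormander and Kashiwara; see \cite{Sjostrand}. Combining a resolvent estimate with a spectral inequality is the scheme of Su, Sun and Yuan \cite{SSY}; see also \cite{GK}. We use neither the fractal uncertainty principle nor the estimates of \cite{DJ,DJN,FGW}.

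\subsection{Notations}
\begin{itemize}
\item Constants, including those in $O(\cdot)$ and $\asymp$, may depend on $\mathfrak g,R,r$ and on the parameters fixed in the statement at hand. They do not otherwise depend on $X$ or $S$, and never on $h$, $u$ or the unit vector $z$.
\item $\|\cdot\|$ is the norm of $L^2(X)$, $\langle v\rangle=(1+|v|^2)^{1/2}$, $\cS$ is the Schwartz space, and $\widehat f(\xi)=\int e^{-iy\cdot\xi}f(y)\,dy$.
\item $\tX$ is the universal cover and $\tS$ is the lift of $S$. Functions on $X$ are identified with their lifts. Passing to its interior, we assume that $S$ is open.
\item A unit vector $z\in S\tX$ has base point $x_z$ and generates the geodesic $\gamma_z$. The geodesic flow is $\varphi_t$, and $dz$ is the Liouville measure.
\item We put
\[
\delta=h^{1/2},\qquad P=\frac h{2i}(\Delta+h^{-2}),\qquad N=2n+1,
\]
and fix $\chi\in C_0^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$.
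\end{itemize}

Section \ref{sec:geom} contains the geometry and Section \ref{sec:packets} the estimates for wave packets. Theorem \ref{thm:hf} is proved in Section \ref{sec:control}, and the other results in Section \ref{sec:obs}.

\section{Dynamics of the geodesic flow and horospherical coordinates}\label{sec:geom}

The cover $\tX$ is a Hadamard manifold. In normal coordinates on any ball of radius $D$, the metric, its inverse and their derivatives are bounded in terms of $\mathfrak g$ and $D$. For $f\ge0$ on $X$ and $\phi\ge0$, polar coordinates and the invariance of $dz$ give
\begin{equation}\label{liouville}
\int_X\int_{T_xX}\phi(|v|)f(\exp_xv)\,dv\,dx=\int_{\R^{n+1}}\phi(|v|)\,dv\int_Xf.
\end{equation}
In particular, if $\tilde x\in\tX$ denotes any lift of $x$, then for fixed $D$
\begin{equation}\label{unfold}
\int_X\Big(\int_{B(\tilde x,D)}f\Big)dx\asymp\int_Xf.
\end{equation}

\subsection{Busemann functions}
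For $z\in S\tX$ let
\[
b_z(x)=\lim_{T\to\infty}\big(d(x,\gamma_z(-T))-T\big).
\]
We recall some standard facts; see \cite{HI}. The function $b_z$ is $C^1$ and depends continuously on $z$. It satisfies $|\nabla b_z|=1$ and $\nabla b_z(\gamma_z(t))=\varphi_tz$. If $z'=\nabla b_z(x)$ for some $x$, then $b_z-b_{z'}$ is constant.

\begin{lemma}\label{lem:buse}
The function $b_z$ is smooth, $|\nabla^kb_z|\le C_k$ for $k\ge1$, and
\[
\nabla^2b_z=\kappa_z\,(g-db_z\otimes db_z),\qquad\kappa_0\le\kappa_z\le\kappa_1.
\]
Moreover, for $z,z'\in S\tX$, $k\ge1$ and $d(x,x')\le D$,
\begin{equation}\label{lip}
|\nabla^k(b_z-b_{z'})(x)|\le C_{k,D}\,|\nabla(b_z-b_{z'})(x')|.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{lip} for $x=x'$, since the case $k=2$ and Gronwall's inequality then give the rest. We may also assume that $z,z'$ are based at $x$. In case (ii), $\kappa_z=1$ and $\nabla^kb_z$ is a fixed polynomial in $g$ and $db_z$, so the lemma is clear.

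In case (i), let $\rho=d(p,\cdot)$, $e_1=\nabla\rho$, $e_2=e_1^\perp$ and $f_m=e_2^m\Delta\rho$. Then $\nabla_{e_1}e_i=0$, $\nabla_{e_2}e_1=f_0e_2$ and $[e_1,e_2]=-f_0e_2$. Applying $e_2$ repeatedly to the Riccati equation gives
\begin{equation}\label{riccati}
e_1f_0+f_0^2=-K,\qquad e_1f_m+(m+2)f_0f_m=Q_m\quad(m\ge1).
\end{equation}
Here $Q_m$ is a polynomial in $f_0,\dots,f_{m-1}$ and the components of $\nabla^iK$, $i\le m$, in the frame $(e_1,e_2)$. By comparison, $\kappa_0\le f_0\le\kappa_1\coth(\kappa_1\rho)$. Induction in \eqref{riccati} then bounds every $f_m$ on $\{\rho\ge1\}$.

Write $f_m(z,T)$ for the value of $f_m$ at $x_z$ when $p=\gamma_z(-T)$. This is a smooth function on $S\tX\times[1,\infty)$. Its differential in $z$ is bounded at $T=1$, by bounded geometry. Rotate $z$ in its fiber at unit speed, and denote the derivative by a dot. For $1-T\le s\le0$ put
\[
f_m(s)=f_m(\varphi_sz,T+s),\qquad Y_0(s)=\exp\int_0^sf_0.
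\]
The variation of $\varphi_sz$ is given by the Jacobi field $Y(s)=Y_0(s)\int_0^sY_0^{-2}$ and its derivative. Since $f_0\ge\kappa_0$, we have $|Y|+|Y'|\le C/Y_0$.

We claim that $|\dot f_m|\le C_m/Y_0$. This holds at $s=1-T$. If it holds for all smaller indices, differentiating \eqref{riccati} gives
\[
\partial_s\big(Y_0^{m+2}\dot f_m\big)=O(Y_0^{m+1}).
\]
Integrating from $1-T$ and using $Y_0'\ge\kappa_0Y_0$ proves the claim.

The tensor $\nabla^k\rho$ is a polynomial in $e_1,e_2$ and the $f_m$. Hence it is bounded on $\{\rho\ge1\}$. By the claim at $s=0$, its value at $x$ is Lipschitz in $z\in S_x\tX$, uniformly in $T$. By the Arzel\`a--Ascoli theorem, $\rho-T\to b_z$ in $C^\infty_{\rm loc}$, and all assertions pass to the limit.
\end{proof}

\subsection{Horospherical coordinates}
Choose linear isometries $\iota_z:\R^n\to z^\perp$ that are Borel in $z$, equivariant under the deck group, and satisfy $\iota_{-z}=\iota_z$. The horosphere $\{b_z=0\}$ is isometric to $\R^n$. Let $F_z(0,\cdot)$ be its isometric parametrization with value $x_z$ and differential $\iota_z$ at $0$. Let $F_z(t,y)$ be the image of $F_z(0,y)$ under the flow of $\nabla b_z$ at time $t$. In these global coordinates $b_z=t$ and
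\[
g=dt^2+J(t,y)^2|dy|^2,\qquad\partial_t\log J=\kappa_z,\qquad J(0,y)=1.
\]
Put $\kappa(z)=\kappa_z(x_z)$ and
\[
j(t)=j_z(t)=J(t,0)=\exp\int_0^t\kappa(\varphi_sz)\,ds.
\]

\begin{lemma}\label{lem:J}
The following hold on $\{t\ge-1\}$.
\begin{itemize}
\item[(a)] $|\nabla^k\log J|\le C_k$ for $k\ge1$.
\item[(b)] For fixed $D$, if $J(t,y)|y-y'|\le D$, then $J(t,y')\asymp J(t,y)$.
\item[(c)] For fixed $k$ and all smooth $f$,
$\sum_{1\le i\le k}|\nabla^if|\asymp\sum_{1\le m+|\beta|\le k}J^{-|\beta|}|\partial_t^m\partial_y^\beta f|$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii), $J=e^t$ and (a) is clear. In case (i), put $e_1=\partial_t$, $e_2=J^{-1}\partial_y$ and $q_m=e_2^m\log J$ for $m\ge1$. Then $q_m=0$ at $t=0$, and $e_1q_m+m\kappa_zq_m$ is a polynomial in $q_1,\dots,q_{m-1}$ and derivatives of $\kappa_z$. So each $q_m$ is bounded. Together with $e_1\log J=\kappa_z$ and $[e_1,e_2]=-\kappa_ze_2$, this gives (a). Part (c) follows, because the frame $\partial_t,J^{-1}\partial_{y_i}$ has bounded covariant derivatives of all orders.

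By (a), $|\nabla_yJ^{-1}|\le L$ for some constant $L$. This gives (b) if $D\le1/(2L)$. In general, decrease $t$ until either this smallness holds or $t=-1$, where $J\asymp1$. This takes a bounded time, during which $J(t,y)$ and $J(t,y')$ change by bounded factors.
\end{proof}

\subsection{Tubes that enter the observation set}
The proof of Theorem \ref{thm:hf} uses Assumption P only through the next lemma.

\begin{lemma}\label{lem:holes}
There are $\nu\in(0,\frac14)$, $D_0\ge1$ and $\varrho_0>0$ with the following property. For every $z$, every unit $\omega\in\R^n$ and every $0<\varrho\le\varrho_0$, there are $s\in[1,2]$ and $t_*\ge2$ such that
\[
D_0^{-1}\le\varrho\,j_z(t_*)\le D_0,\qquad
F_z\big([t_*-\tfrac r2,t_*+\tfrac r2]\times\varrho\overline B(s\omega,3\nu)\big)\subset\tS.
\]
\end{lemma}

\begin{proof}
Let $L$ bound $|\nabla\log J|$ on $\{t\ge-1\}$, and put $L_1=e^{L(R+1)}$ and $y_0=\frac32\varrho\omega$. Choose $t_0$ with $\varrho J(t_0,y_0)=2RL_1$, and let $x_0=F_z(t_0,y_0)$. If $\varrho_0$ is small, then $t_0\ge R+2$. On $B(x_0,R+1)$ we have
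\[
2R\le\varrho J\le2RL_1^2.
\]
Hence $|y-y_0|\le\varrho/2$ on $\overline B(x_0,R)$.

The surface $F_z(\R\times\R\omega)$ is a complete totally geodesic plane through $x_0$. Indeed, it is $\tX$ in case (i), and a vertical half-plane of the upper half-space model in case (ii). By Assumption P it contains a point $x_*=F_z(t_*,\varrho s\omega)\in\overline B(x_0,R)$ with $B(x_*,r)\subset\tS$. Thus $s\in[1,2]$ and $t_*\ge2$. Lemma \ref{lem:J}(b) gives the bounds on $\varrho j_z(t_*)$.

Take $\nu=r/(24RL_1^2)$. A coordinate segment from $x_*$ to a point of the stated box has length at most $r/2+6\nu RL_1^2<r$ as long as it stays in $B(x_*,r)$. So it never leaves that ball.
\end{proof}

\section{Semiclassical analysis of wave packets}\label{sec:packets}

By a \emph{family} we mean a collection $\Phi=(\Phi_z)_{z\in S\tX}$ of functions in $C_0^\infty(\tX)$ that is Borel in $z$ and equivariant under the deck group. For $u\in L^2(X)$ we set
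\[
\cN(u;\Phi)^2=h^{-n}\int_{SX}\Big|\int_{\tX}u\,\Phi_z\Big|^2dz,\qquad\cN(\Phi)=\sup_{\|u\|=1}\cN(u;\Phi).
\]
Both are seminorms in $\Phi$. For $u\in C_0^\infty(X)$, integration by parts gives
\begin{equation}\label{green}
\cN(u;P\Phi)=\cN(Pu;\Phi).
\end{equation}

\subsection{A Bessel inequality}

\begin{lemma}\label{lem:bessel}
Fix $D\ge1$ and let $\delta/D\le w\le\ell\le D$. Let $\Phi_z=\ell^{-1}w^{-n/2}a_ze^{ib_z/h}$ be a family with $\supp a_z\subset B(x_z,D)$ and
\[
|\nabla^ka_z(x)|\le w^{-k}\big(1+w^{-1}d(x,\gamma_z([-\ell,\ell]))\big)^{-2N},\qquad0\le k\le N.
\]
Then $\cN(\Phi)\le C$, with $C$ independent of $w$ and $\ell$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Suppose first that $a_z$ is supported within distance $w$ of $\gamma_z([-\ell,\ell])$. Let $z,z'$ be based in a ball $B(x_0,1)$, and put $\alpha(z,z')=|z'-\nabla b_z(x_{z'})|$. By \eqref{lip}, on $B(x_0,D+1)$ the phase $b_z-b_{z'}$ has gradient of size $\asymp\alpha(z,z')$, and its higher derivatives are $O(\alpha(z,z'))$. The support of $a_z$ has volume $O(\ell w^n)$. Integrating by parts $N$ times, we get
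\begin{equation}\label{gram}
|\langle\Phi_z,\Phi_{z'}\rangle_{L^2(\tX)}|\le C\ell^{-1}\big(1+\alpha(z,z')w/h\big)^{-N}.
\end{equation}

Fix $z$, and suppose that the two supports meet and that $\alpha(z,z')\le\alpha$. There are $t,t'\in[-\ell,\ell]$ with $d(\gamma_z(t),\gamma_{z'}(t'))\le2w$. If $\Theta_s$ is the flow of $\nabla b_z$, the curve $s\mapsto\Theta_{-s}(\gamma_{z'}(s))$ has speed $O(\alpha)$ for $|s|\le\ell$. Hence
\[
d\big(x_{z'},\gamma_z(t-t')\big)\le C(w+\alpha\ell).
\]
Once $x_{z'}$ is given, $z'$ lies in a cap of radius $\alpha$. So these $z'$ form a set of measure at most $C\ell\,\alpha^n(w+\alpha\ell)^n$. For $\alpha=2^mh/w$, $m\ge0$, this is at most $C\ell\,4^{mn}h^n$, because $w^2\ge h/D^2$. Since $N>2n$, summing \eqref{gram} over $m$ gives
\[
\int_{x_{z'}\in B(x_0,1)}|\langle\Phi_z,\Phi_{z'}\rangle|\,dz'\le Ch^n.
\]
By Schur's test and the $TT^*$ argument,
\[
h^{-n}\int_{x_z\in B(x_0,1)}\Big|\int u\,\Phi_z\Big|^2dz\le C\int_{B(x_0,D+1)}|u|^2.
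\]
Now integrate over $x_0\in X$ and use \eqref{unfold}.

\emph{Step 2.} In general, decompose $a_z$ dyadically in the distance to $\gamma_z([-\ell,\ell])$, with smooth cutoffs in normal coordinates at $x_z$. The $m$-th piece is supported within distance $w_m=C2^mw$ of the segment, and it vanishes unless $w_m\le CD$. Its derivatives of order $k\le N$ are $O(2^{-mN}w_m^{-k})$. By Step 1, with $w_m$, $\ell_m=\max(\ell,w_m)$ and a larger $D$, it contributes $O(2^{-mN}2^{m(1+n/2)})$. This is summable.
\end{proof}

\subsection{Wave packets and long beams}
Write $v=(\tau,\eta)\in\R\times\R^n$, and use the rescaled normal coordinates $x=\exp_{x_z}(\delta\tau z+\delta\iota_z\eta)$. For an amplitude $a=a_z(v)$ define
\[
\cW_z[a]=\delta^{-1-n/2}\chi(\delta|v|/4)\,a_z(v)\,e^{i\tau/\delta},\qquad
\|a\|_*=\sup_{z,v}\max_{|\beta|\le N}\langle v\rangle^{3N}|\partial^\beta a_z(v)|.
\]
For an amplitude $A=A_z(t,\eta)$ define, in horospherical coordinates,
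\[
\cB_z[A]=(\delta J)^{-n/2}e^{it/h}A_z(t,y/\delta).
\]
Amplitudes are always smooth, Borel in $z$, and invariant under the deck group.

\begin{lemma}\label{lem:W}
We have $\cN(\cW[a])\le C\|a\|_*$.
\end{lemma}

\begin{proof}
For $\delta|v|\le8$, all $v$-derivatives of positive order of $\tau/\delta-b_z/h$ are $O(\langle v\rangle)$. So Lemma \ref{lem:bessel} applies with $w=\ell=\delta$.
\end{proof}

\begin{lemma}\label{lem:B}
Fix $D\ge1$. Suppose that $A_z$ is supported in $\{t\ge-1,\ \delta j_z(t)\langle\eta\rangle\le D\}$ and that
\[
|\partial_t^m\partial_\eta^\beta A_z|\le(\delta j_z(t))^{-m}\langle\eta\rangle^{-2N},\qquad m+|\beta|\le N.
\]
Then $\cN(\cB[A])\le C|\log h|$ for $h\le\frac12$. If moreover $\delta j_z(t)\ge1/D$ on $\supp A_z$, then $\cN(\cB[A])\le C$.
\end{lemma}

\begin{proof}
Take $\chi_1\in C_0^\infty((-1,1))$ with $\sum_{m\in\Z}\chi_1(t-m)=1$. For $l,m\in\Z$ let
\[
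Z_{l,m}=\{z:\ e^{\kappa_0l}\le j_z(m)<e^{\kappa_0(l+1)}\}.
\]
Fix $l$. Since $j_z(m+1)\ge e^{\kappa_0}j_z(m)$, the sets $Z_{l,m}$ are pairwise disjoint. Since $j_z(m)=1/j_{\varphi_mz}(-m)$, so are the sets $\varphi_m(Z_{l,m})$. We can therefore define a family $\Phi^l$ by
\[
\Phi^l_{\varphi_mz}=\cB_z[\chi_1(t-m)A]\qquad(z\in Z_{l,m},\ m\in\Z),
\]
and by zero elsewhere. By the invariance of $dz$, $\cN(\cB[A])\le\sum_l\cN(\Phi^l)$.

Put $w=\delta e^{\kappa_0l}$. By Lemma \ref{lem:J}(b), on the support of $\Phi^l_{\varphi_mz}$ we have $\delta J\asymp w$, and the distance from $F_z(t,\delta\eta)$ to $\gamma_z(t)$ is $O(w|\eta|)=O(1)$. Also $t=b_{\varphi_mz}+m$. By Lemma \ref{lem:J}(a),(c), a fixed multiple of $\Phi^l$ satisfies the hypotheses of Lemma \ref{lem:bessel} with this $w$ and with $\ell\asymp1$. Thus $\cN(\Phi^l)\le C$.

Finally, $\Phi^l=0$ unless $\delta/C\le w\le C$, which leaves $O(|\log h|)$ values of $l$. Under the extra hypothesis $w\asymp1$, which leaves $O(1)$ values.
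\end{proof}

\subsection{Recovering the norm}
Fix a radial $a_0\in C_0^\infty(\{|v|<1\})$ with $\|a_0\|_{L^2}=1$, and put $a_s(v)=e^{is\tau}a_0(v)$.

\begin{lemma}\label{lem:lower}
There are $\Lambda,C$ such that, for small $h$ and all $u\in C_0^\infty(X)$,
\[
\|u\|\le C\sup_{|s|\le\Lambda}\cN(u;\cW[a_s])+C\|Pu\|.
\]
\end{lemma}

\begin{proof}
Put $U_x(v)=a_0(v)u(\exp_x\delta v)$ for $v\in T_xX$. By \eqref{liouville}, $\int_X\|U_x\|_{L^2}^2\,dx=\|u\|^2$. Comparing $\Delta$ with the flat Laplacian in normal coordinates gives
\[
|(1+h\Delta_v)U_x|\le C\delta\,\mathbf 1_{|v|\le1}\big(|Pu|+|u|+h|\nabla u|+h^2|\nabla^2u|\big)(\exp_x\delta v).
\]
By Bochner's formula, $h\|\nabla u\|+h^2\|\nabla^2u\|\le C(\|u\|+\|Pu\|)$. Outside the shell $\big||\xi|-\delta^{-1}\big|\le\Lambda$ we have $\big|1-h|\xi|^2\big|\ge\delta\Lambda$. So Plancherel's theorem and \eqref{liouville} give, for $\delta\Lambda\le1$,
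\[
\|u\|^2\le C\delta^{-n}\int_{-\Lambda}^\Lambda\int_{SX}\big|\widehat{U}_{x_z}\big(-(\delta^{-1}+s)z\big)\big|^2dz\,ds+C\Lambda^{-2}\big(\|u\|^2+\|Pu\|^2\big),
\]
with $C$ independent of $\Lambda$. Fix $\Lambda$ so that $C\Lambda^{-2}\le\frac12$. The first term on the right equals
\[
C\int_{-\Lambda}^\Lambda\cN(u;\cW[a_s/\mathrm{Jac}])^2\,ds,
\]
where $\mathrm{Jac}$ is the Jacobian of $\exp_{x_z}$ at $\delta v$. Since $\|a_s/\mathrm{Jac}-a_s\|_*=O(\delta)$, Lemma \ref{lem:W} completes the proof.
\end{proof}

\section{Uniform semiclassical control}\label{sec:control}

Since $X$ is complete, $C_0^\infty(X)$ is a core for $\Delta$. So we take $u\in C_0^\infty(X)$, put
\[
\Obs(u)=\|u\|_{L^2(S)}+|\log h|\,\|Pu\|,
\]
and prove that $\|u\|\le C\Obs(u)$. Note that $\Obs(\bar u)=\Obs(u)$.

\subsection{Good tubes and key estimates}
Let $\nu,D_0,\varrho_0$ be as in Lemma \ref{lem:holes}. Fix a finite $\nu$-dense subset $\mathcal Q$ of $\{\eta\in\R^n:1\le|\eta|\le2\}$. Call $G\subset\mathcal Q$ \emph{admissible} if every ray from the origin meets $\bigcup_{p\in G}\overline B(p,\nu)$.

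For an integer $k\ge0$, let $G_k(z)$ be the set of $p\in\mathcal Q$ for which some rational $t_*>1$ satisfies
\begin{equation}\label{good}
\frac1{2D_0}\le2^k\delta j_z(t_*)\le2D_0,\qquad
F_z\big([t_*-\tfrac r4,t_*+\tfrac r4]\times2^k\delta\,\overline B(p,2\nu)\big)\subset\tS.
\end{equation}
We always use the first such $t_*$ in a fixed enumeration of $\mathbb Q$. Then $G_k(z)$ and $t_*$ are Borel in $z$ and invariant under the deck group. By Lemma \ref{lem:holes}, $G_k(z)$ is admissible if $2^k\delta\le\varrho_0$.

Fix a smooth real function $\theta$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\theta'$ even. For $\kappa_\pm\in[\kappa_0,\kappa_1]$ define operators on $\cS(\R^n)$ by
\[
M_{\kappa_+,\kappa_-}\psi=e^{i\kappa_+|\eta|^2/2}\exp\Big(\frac{-i\Delta_\eta}{2(\kappa_++\kappa_-)}\Big)\psi,\qquad M_z=M_{\kappa(z),\kappa(-z)}.
\]

The first key estimate controls the packets that reach $S$.

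\begin{proposition}\label{prop:beam}
Fix $k\ge0$, $p\in\mathcal Q$ and $\psi\in C_0^\infty(2^kB(p,2\nu))$. Let $a_z=\theta'\otimes M_z\psi$ if $p\in G_k(z)$, and $a_z=0$ otherwise. Then for small $h$,
\[
\cN(u;\cW[a])\le C\big(\Obs(u)+\delta|\log h|\,\|u\|\big).
\]
\end{proposition}

The second says that these profiles and their time reversals approximate any profile.

\begin{proposition}\label{prop:approx}
Fix $f\in\cS(\R^n)$ and $\varepsilon>0$. There are $k_0$ and finitely many lists
\[
(\psi^+_{k,p},\psi^-_{k,p})_{0\le k\le k_0,\ p\in\mathcal Q},\qquad\psi^\pm_{k,p}\in C_0^\infty(2^kB(p,2\nu)),
\]
with the following property. For any $\kappa_\pm\in[\kappa_0,\kappa_1]$ and any admissible sets $G_0^\pm,\dots,G_{k_0}^\pm$, one of the lists satisfies $\psi^\pm_{k,p}=0$ for $p\notin G_k^\pm$, and
\[
\Big\|\theta'\otimes\Big(f-\sum_{k,p}M_{\kappa_+,\kappa_-}\psi^+_{k,p}-\sum_{k,p}\overline{M_{\kappa_-,\kappa_+}\psi^-_{k,p}}\Big)\Big\|_*<\varepsilon.
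\]
\end{proposition}

We first deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:hf}]
We claim that for every $a\in C_0^\infty(\R^{n+1})$ and $\varepsilon>0$,
\begin{equation}\label{claim}
\cN(u;\cW[a])\le C_{a,\varepsilon}\Obs(u)+C_*\varepsilon\|u\|\qquad\text{for }h<h_0(a,\varepsilon),
\end{equation}
where $C_*$ depends only on $\mathfrak g$.

Write $a=\theta'\otimes f+\partial_\tau c$, with $f=\int a\,d\tau$ and $c\in C_0^\infty(\R^{n+1})$. In normal coordinates the metric is Euclidean up to second order, so
\[
\delta P\,\cW_z[c]=\cW_z[\partial_\tau c+c'_z],\qquad\|c'\|_*=O(\delta).
\]
By \eqref{green} and Lemma \ref{lem:W}, $\cN(u;\cW[\partial_\tau c])\le C_a\delta(\|Pu\|+\|u\|)$.

Apply Proposition \ref{prop:approx} to $f$ and $\varepsilon$, and take $h$ so small that $2^{k_0}\delta\le\varrho_0$. For each $z$, choose the first list that works for $\kappa_\pm=\kappa(\pm z)$ and $G_k^\pm=G_k(\pm z)$. This choice is Borel. By Lemma \ref{lem:W}, the remainder contributes at most $C\varepsilon\|u\|$, with $C$ depending only on $\mathfrak g$. Each of the finitely many functions $\psi^+_{k,p}$ is handled by Proposition \ref{prop:beam}. For the functions $\psi^-_{k,p}$ we use
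\[
\cW_z\big[\theta'\otimes\overline{M_{-z}\psi}\big]=\overline{\cW_{-z}[\theta'\otimes M_{-z}\psi]}.
\]
Since $z\mapsto-z$ preserves $dz$, they are handled by Proposition \ref{prop:beam} applied to $\bar u$. As $\delta|\log h|\to0$, this proves \eqref{claim}.

The set $\{a_s:|s|\le\Lambda\}$ has a finite $\varepsilon$-net for $\|\cdot\|_*$. Applying \eqref{claim} to the net and using Lemmas \ref{lem:W} and \ref{lem:lower}, we get
\[
\|u\|\le C_\varepsilon\Obs(u)+C\varepsilon\|u\|\qquad\text{for }h<h_0(\varepsilon),
\]
with $C$ independent of $\varepsilon$. Choose $\varepsilon=1/(2C)$.
\end{proof}

\subsection{Packets that reach the observation set: propagation}

\begin{proof}[Proof of Proposition \ref{prop:beam}]
Let $p\in G_k(z)$ and let $t_*$ be as in \eqref{good}. For other $z$, all amplitudes are taken to be zero. We work on $-1\le t\le t_*+1$, where $j\ge1/C$ and $\delta j\le C$. We write $A=O_\cS(m(t))$ if every Schwartz seminorm in $\eta$ of $A$ and of each of its $t$-derivatives is $O(m(t))$.

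\emph{Step 1. The beam.} In horospherical coordinates,
\[
J^{n/2}\Delta J^{-n/2}=\partial_t^2+\nabla_y\cdot J^{-2}\nabla_y+q,
\]
where the function $q=J^{n/2}\Delta(J^{-n/2})$ is bounded with all its covariant derivatives. Hence $P\,\cB_z[A]=\cB_z[\cP A]$, with
\[
\cP=\partial_t+\frac1{2i}\nabla_\eta\cdot J(t,\delta\eta)^{-2}\nabla_\eta+\frac h{2i}(\partial_t^2+q).
\]
Let $\cP_0=\partial_t+\frac1{2i}j^{-2}\Delta_\eta$. On a region $\delta j\langle\eta\rangle\le D$, Lemma \ref{lem:J} gives $\partial_t^m\partial_y^\beta J^{-2}=O(j^{|\beta|-2})$. So on this region the coefficients of $\cP-\cP_0$ are $O(\delta\langle\eta\rangle)$, with all their derivatives in $(t,\eta)$.

The equation $\cP_0A^0=0$ is solved by
\[
A^0(t)=e^{-i\sigma(t)\Delta_\eta/2}\psi,\qquad\sigma(t)=\int_t^\infty j^{-2}.
\]
Since $\sigma$ and its derivatives are $O(j^{-2})$, we have $A^0-\psi=O_\cS(j^{-2})$. Put
\[
A^1=\psi+\chi(\delta j|\eta|)(A^0-\psi).
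\]
This is supported in $\{\delta j\langle\eta\rangle\le D\}$ for a fixed $D$. The function $1-\chi(\delta j|\eta|)$ and its derivatives are $O(\delta j\langle\eta\rangle)$. Therefore
\begin{equation}\label{A1}
A^1-A^0=O_\cS(\delta),\qquad A^1-\psi=O_\cS(j^{-2}),\qquad\cP A^1=O_\cS(\delta).
\end{equation}

\emph{Step 2. Cutting off both ends.} Let $\theta_*(t)=\theta(4(t_*-t)/r)$ and $A=\theta(t/\delta)\theta_*(t)A^1$. On $\supp\theta_*'$ we have $\delta j\asymp1$, so $j^{-2}=O(h)$ there. By \eqref{A1},
\[
\cP A=\delta^{-1}A^{\rm in}+\theta_*'\psi+\delta A^{\rm err},
\]
where
\[
A^{\rm in}=\theta'(t/\delta)\big(A^1-ih\,\partial_tA^1\big)+\frac\delta{2i}\theta''(t/\delta)A^1,
\]
and fixed multiples of $A$ and $A^{\rm err}$ satisfy the hypotheses of Lemma \ref{lem:B}. So does a fixed multiple of $\theta_*'\psi$, including the extra hypothesis. By \eqref{good}, $\cB_z[\theta_*'\psi]$ is supported in $\tS$, so it only sees $\mathbf 1_Su$. Hence \eqref{green} and Lemma \ref{lem:B} give
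\begin{equation}\label{in}
\cN\big(u;\delta^{-1}\cB[A^{\rm in}]\big)\le C\big(|\log h|\,\|Pu\|+\|u\|_{L^2(S)}+\delta|\log h|\,\|u\|\big).
\end{equation}

\emph{Step 3. The initial packet.} The functions $j_z(t)\sigma(t)$ and $j_{-z}(-t)$ both solve the scalar Jacobi equation along $\gamma_z$. Both tend to zero with their derivatives as $t\to+\infty$, so they are proportional. Comparing logarithmic derivatives at $t=0$ gives $\kappa(z)-1/\sigma(0)=-\kappa(-z)$. Thus
\begin{equation}\label{Mz}
M_z\psi=e^{i\kappa(z)|\eta|^2/2}A^0(0).
\end{equation}

For small $h$, $\cB_z[A^{\rm in}]$ is supported in $\{|t|\le\delta,\ |y|\le3\}\subset B(x_z,4)$. Hence
\[
\delta^{-1}\cB_z[A^{\rm in}]=\cW_z[\tilde a],\qquad\tilde a_z=e^{i(t/h-\tau/\delta)}J^{-n/2}A^{\rm in}.
\]
As a function of $v'=(t,y)/\delta$, the factor $J^{-n/2}A^{\rm in}$ equals $\theta'\otimes A^0(0)+O(\delta)$ in $\cS(\R^{n+1})$, by \eqref{A1}.

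On $B(x_z,4)$, the change between normal and horospherical coordinates and its inverse have bounded derivatives, and its differential at the origin is the identity. So $|v'|\asymp|v|$ there. With $v=(\tau,\eta)$, Taylor's formula and Lemma \ref{lem:buse} show that
\[
v'-v\qquad\text{and}\qquad t/h-\tau/\delta-\kappa(z)|\eta|^2/2
\]
are $O(\delta\langle v\rangle^3)$, with all their $v$-derivatives. Use these bounds and the mean value theorem for $|v|\le\delta^{-1/3}$, and the rapid decay of the amplitudes for $|v|\ge\delta^{-1/3}$. With \eqref{Mz}, this gives $\|\tilde a-a\|_*=O(\delta)$. The proposition follows from \eqref{in} and Lemma \ref{lem:W}.
\end{proof}

\subsection{All other packets: a uniqueness theorem}

\begin{lemma}\label{lem:unique}
Let $f\in\cS'(\R^n)$ vanish on a nonempty open set, and let $0<\nu'\le1$. Suppose that for every unit vector $\omega$ there is a sequence $\lambda_k\to\infty$ with $\widehat f=0$ on $B(\lambda_k\omega,\nu'\lambda_k)$. Then $f=0$.
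\end{lemma}

\begin{proof}
Let $\rho_\epsilon=\epsilon^{-n}\rho(\cdot/\epsilon)$ be a compactly supported mollifier. The functions $\widehat\rho(\epsilon\,\cdot)(\rho_\epsilon*f)$ lie in $\cS$ and converge to $f$ as distributions. For small $\epsilon$ they satisfy the hypotheses with $\nu'/2$. So we may assume that $f\in\cS$.

Suppose that $f\ne0$. Take a point outside $\supp f$ and a nearest point of $\supp f$. After a translation and a dilation, $0\in\supp f$ and $f=0$ on $B(\omega,1)$ for some unit vector $\omega$. Normalize $f$ so that $\|f\|_{L^1},\|\widehat f\|_{L^1}\le1$. For $\lambda=\lambda_k\ge1$ and $\zeta\in\C^n$ put
\[
I_\lambda(\zeta)=\int e^{-\lambda(\zeta-y)^2/2}f(y)\,dy=(2\pi\lambda)^{-n/2}\int e^{i\zeta\cdot\xi-|\xi|^2/(2\lambda)}\widehat f(\xi)\,d\xi.
\]
Let $0<s<\frac12$, and let $x\in\R^n$ with $|x|\le s^2$. The function
\[
U(\alpha+i\beta)=\lambda^{-1}\log\big|I_\lambda(x+(\alpha+i\beta)\omega)\big|+\tfrac12(\alpha^2-\beta^2)
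\]
is subharmonic on $\C$, or identically $-\infty$. The two formulas for $I_\lambda$ give
\[
2U\le\alpha^2-\dist(x+\alpha\omega,\supp f)^2,\qquad
2U\le\alpha^2-\dist(-\beta\omega,\lambda^{-1}\supp\widehat f)^2.
\]

Consider the rectangle $-s\le\alpha\le1-s$, $|\beta|\le2$. For $0\le\alpha\le1$ we have $\dist(x+\alpha\omega,\supp f)\ge\alpha-s^2$. So the first bound gives $U\le s^2$ on the whole rectangle. The second gives $U\le s^2-\nu'^2/8$ on the boundary segment $\alpha=-s$, $|\beta+1|\le\nu'/2$. By Hopf's lemma, the harmonic measure of this segment seen from $0$ is at least $cs$, with $c=c(\nu')>0$. Hence
\[
U(0)\le s^2-cs\nu'^2/8.
\]
Fix $s$ so small that the right side is negative. Then $I_{\lambda_k}(x)$ decays exponentially in $\lambda_k$ for $|x|\le s^2$. But $(\lambda/2\pi)^{n/2}I_\lambda(x)\to f(x)$. So $f$ vanishes near $0$, which contradicts $0\in\supp f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
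Let $\mathcal G$ be the finite set of admissible subsets of $\mathcal Q$. Fix a point $(\kappa_\pm,(G_k^\pm)_{k\ge0})$ of the compact space
\[
\mathcal K=[\kappa_0,\kappa_1]^2\times\mathcal G^{\N}\times\mathcal G^{\N},
\]
and put $O^\pm=\bigcup_{k\ge0}\bigcup_{p\in G_k^\pm}2^kB(p,2\nu)$. We claim that the linear space
\begin{equation}\label{span}
\big\{M_{\kappa_+,\kappa_-}\psi^++\overline{M_{\kappa_-,\kappa_+}\psi^-}:\ \psi^\pm\in C_0^\infty(O^\pm)\big\}
\end{equation}
is dense in $\cS(\R^n)$.

Let $\phi\in\cS'$ annihilate it. Put $\mu=\kappa_++\kappa_-$ and $\mathcal U=e^{i\Delta_\eta/(2\mu)}$, and let $m_c$ be multiplication by $e^{ic|\eta|^2/2}$. Then
\[
\phi_+=\mathcal U^{-1}m_{\kappa_+}\phi\ \text{ vanishes on }O^+,\qquad
\phi_-=\mathcal Um_{-\kappa_-}\phi\ \text{ vanishes on }O^-.
\]
Let $\mathcal F_\mu\psi(\eta)=\widehat\psi(\mu\eta)$. The formula for the kernel of $\mathcal U$ reads $\mathcal U=c_\mu m_\mu\mathcal F_\mu m_\mu$ with $c_\mu\ne0$. Also $\mathcal U\mathcal F_\mu=\mathcal F_\mu m_{-\mu}$. Therefore
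\[
\phi_-=\mathcal Um_{-\mu}\mathcal U\phi_+=c_\mu\mathcal F_\mu\phi_+,
\]
and $\widehat{\phi_+}$ vanishes on $\mu O^-$. By admissibility, for every unit $\omega$ and every $k$ there is $s\in[\frac12,3]$ with $2^kB(s\omega,\nu)\subset O^-$. Lemma \ref{lem:unique} with $\nu'=\nu/3$ gives $\phi_+=0$, so $\phi=0$. The claim follows from the Hahn--Banach theorem.

Choose an element $f_1$ of \eqref{span} with $\|\theta'\otimes(f-f_1)\|_*<\varepsilon$. By a partition of unity, split the corresponding $\psi^\pm$ into finitely many pieces $\psi^\pm_{k,p}$ with $p\in G_k^\pm$. This list involves only finitely many of the sets $G_k^\pm$, and $M_{\kappa_+,\kappa_-}\psi\in\cS$ depends continuously on $\kappa_\pm$. So the same list works on a neighborhood of the chosen point of $\mathcal K$. Finitely many such neighborhoods cover $\mathcal K$, and we let $k_0$ be the largest index that occurs in their lists.
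\end{proof}

\section{Proof of observability}\label{sec:obs}

Adding a constant to $V$ only changes the phase of $u(t)$. So we assume that $V\ge0$ and put $H=-\Delta+V\ge0$. Constants may now depend on a bound for $\|V\|_{L^\infty}$, but not on $T$ or on the energy $E$ below.

\subsection{Observability at high frequency}
Apply Theorem \ref{thm:hf} with $h=\lambda^{-1/2}$ and absorb $V$. This gives $C_1\ge1$ and $E_0\ge e^2$ such that, for all $f$ in the domain of $H$,
\begin{equation}\label{resolvent}
\|f\|\le C_1\|f\|_{L^2(S)}+m(\lambda)\|(H-\lambda)f\|,\qquad m(\lambda)=\frac{C_1\log\lambda}{\sqrt\lambda},\quad\lambda\ge E_0.
\end{equation}
The next lemma follows the argument of Burq and Zworski \cite{BZ}.

\begin{lemma}\label{lem:high}
There is $c>0$ such that, if $E\ge E_0$ and $m(E)\le cT$, then
\[
T^{1/2}\|f\|\le C\|e^{-itH}f\|_{L^2((T/3,2T/3)\times S)}\qquad\text{for }f\in\operatorname{Ran}\mathbf 1_{H\ge2E}.
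\]
\end{lemma}

\begin{proof}
We may assume that $f$ is in the domain of $H$. On $\operatorname{Ran}\mathbf 1_{H\ge2E}$, the estimate \eqref{resolvent} holds for all real $\lambda$ with $m(E)$ in place of $m(\lambda)$. For $\lambda\ge E$ this is because $m$ decreases. For $\lambda<E$ it follows from the spectral theorem and $E^{-1}\le m(E)$.

Fix $0\ne\chi_2\in C_0^\infty((\frac13,\frac23))$. Apply this estimate to $\int e^{it\lambda}\chi_2(t/T)e^{-itH}f\,dt$ and take $L^2$ norms in $\lambda$. Plancherel's theorem gives
\[
T^{1/2}\|f\|\le C\|e^{-itH}f\|_{L^2((T/3,2T/3)\times S)}+Cm(E)T^{-1/2}\|f\|.
\]
The last term is absorbed if $c$ is small.
\end{proof}

\subsection{A spectral inequality}
We use the classical H\"older stability estimate for the elliptic Cauchy problem \cite{LR}; see \cite{ARRV} for the dependence of the constants. Let $g$ be a smooth metric on the Euclidean ball $B_{R+2}\subset\R^{n+1}$. Let $U\in H^2((0,3)\times B_{R+2})$ solve $(\partial_s^2+\Delta_g-V)U=0$ with $U|_{s=0}=0$. Then
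\begin{equation}\label{interp}
\|U\|_{L^2((1,2)\times B_{R+1})}\le C\,\|\partial_sU|_{s=0}\|_{L^2(B_r)}^{\vartheta}\,\|U\|_{H^1((0,3)\times B_{R+2})}^{1-\vartheta}.
\end{equation}
Here $C$ and $\vartheta\in(0,1)$ depend only on $n,R,r$ and on bounds for $\|V\|_{L^\infty}$ and for the ellipticity and Lipschitz constants of $g$.

The deduction of the next lemma follows \cite{JL}. For spectral inequalities for $\Delta$ from thick sets, uniform in the injectivity radius, see \cite{DLR}.

\begin{lemma}\label{lem:low}
If $E\ge1$ and $f\in\operatorname{Ran}\mathbf 1_{H\le E}$, then $\|f\|\le e^{C\sqrt E}\|f\|_{L^2(S)}$.
\end{lemma}

\begin{proof}
Let $U(s)=H^{-1/2}\sinh(s\sqrt H)f$. Given $x\in\tX$, choose $x_*$ with $d(x,x_*)\le R$ and $B(x_*,r)\subset\tS$. In normal coordinates at $x_*$, \eqref{interp} gives
\[
\|U\|^2_{L^2((1,2)\times B(x,1))}\le C\|\mathbf 1_{\tS}f\|^{2\vartheta}_{L^2(B(x,R+1))}\|U\|^{2-2\vartheta}_{H^1((0,3)\times B(x,2R+2))}.
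\]
Integrate over $x\in X$, and use H\"older's inequality and \eqref{unfold}. By the spectral theorem,
\[
\|U\|_{L^2((1,2)\times X)}\ge\|f\|,\qquad\|U\|_{H^1((0,3)\times X)}\le Ce^{3\sqrt E}\|f\|.
\]
Hence $\|f\|\le C\|f\|_{L^2(S)}^\vartheta(e^{3\sqrt E}\|f\|)^{1-\vartheta}$, which proves the lemma.
\end{proof}

\subsection{Combining the two frequency ranges}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Let $\sqrt E=LT^{-1}\log(2/T)$, where $L$ is a large constant to be chosen. The constants $C$ below do not depend on $L$. We have $m(E)\le CTL^{-1}\log L$, so Lemma \ref{lem:high} applies when $L$ is large.

Take $\rho\in\cS(\R)$ with $0\le\widehat\rho\le1$, $\widehat\rho=1$ on $[-3,3]$ and $\supp\widehat\rho\subset[-4,4]$. Put
\[
\phi(t)=\mathbf 1_{|t|\le T/3}\,E\rho(Et)\,e^{-Et^2/T}.
\]
Then $\|\phi\|_{L^1}\le C$. Removing the indicator changes $\widehat\phi$ by at most $Ce^{-ET/9}$. Without it, $\widehat\phi$ is the convolution of $\widehat\rho(\cdot/E)$ with a Gaussian probability density of variance $2E/T$, which has mass at most $2e^{-ET/4}$ outside $[-E,E]$. So with $\epsilon=Ce^{-ET/9}$,
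\[
|1-\widehat\phi|\le\epsilon\ \text{ on }[0,2E],\qquad|\widehat\phi|\le\epsilon\ \text{ on }[5E,\infty).
\]
For large $L$ we have $\epsilon\le\frac12$.

Let $\mathcal I=T^{-1/2}\|u\|_{L^2((0,T)\times S)}$ and $f=(1-\widehat\phi(H))u_0$. Since
\[
e^{-itH}f=u(t)-\int\phi(s)u(t+s)\,ds,
\]
we have $\|e^{-itH}f\|_{L^2((T/3,2T/3)\times S)}\le CT^{1/2}\mathcal I$. Also $\|\mathbf 1_{H<2E}f\|\le\epsilon\|u_0\|$. Lemma \ref{lem:high}, applied to $\mathbf 1_{H\ge2E}f$, gives
\[
\|\mathbf 1_{H>5E}u_0\|\le2\|\mathbf 1_{H\ge2E}f\|\le C(\mathcal I+\epsilon\|u_0\|).
\]
Next apply Lemma \ref{lem:low} to $\mathbf 1_{H\le5E}u(t)$ and average over $t\in(0,T)$:
\[
\|\mathbf 1_{H\le5E}u_0\|\le e^{C\sqrt E}\big(\mathcal I+\|\mathbf 1_{H>5E}u_0\|\big).
\]
Together these give
\[
\|u_0\|\le e^{C\sqrt E}\,\mathcal I+e^{C\sqrt E-ET/9}\|u_0\|.
\]
Since $T\sqrt E\ge L\log2$, the last coefficient is at most $\frac12$ for a fixed large $L$. This proves \eqref{obs} with $C_T=4T^{-1}e^{2C\sqrt E}$, which is bounded as stated.
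\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:covers}]
Every geodesic plane $\exp_x(\Pi)$ in $M$ meets $\Omega$. In case (a) the plane is all of $M$. In case (b) we use the theorem of Ratner and Shah (see \cite{Shah}): in a compact hyperbolic manifold, the closure of a geodesic plane is a compact immersed totally geodesic submanifold. This closure meets the open set $\Omega$, and so the plane does too.

The bundle of tangent two-planes of $M$ is compact. Hence $(M,\Omega)$ satisfies Assumption P for some $R,r$. Assumptions G and P pass to every cover with the same constants, and Theorem \ref{thm:obs} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
If $d(\cdot,A)$ is bounded, then Assumption P holds, and Theorem \ref{thm:obs} gives observability in every time.

Conversely, suppose that \eqref{obs} holds for some $T$. Let $d(x,S)=L+2$ with $L>0$, and put $u_0=(2-d(x,\cdot))_+$. The Bishop--Gromov inequality gives $\|\nabla u_0\|\le C\|u_0\|$. By conservation of energy, $\|\nabla u(t)\|\le C\|u_0\|$. The function $\zeta=\min\{1,(d(x,\cdot)-2)_+/L\}$ equals $1$ on $S$ and vanishes on $\supp u_0$. Moreover,
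\[
\frac d{dt}\int_X\zeta|u|^2\le\frac2L\|u\|\,\|\nabla u\|\le\frac CL\|u_0\|^2.
\]
So \eqref{obs} gives $1\le CC_TT^2/L$. Hence $d(\cdot,S)$ is bounded, and so is $d(\cdot,A)$.
\end{proof}

\begin{thebibliography}{ARRV09}

\bibitem[ARRV09]{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems 25 (2009), 123004.

\bibitem[AR12]{AR} N. Anantharaman and G. Rivi\`ere, \emph{Dispersion and controllability for the Schr\"odinger equation on negatively curved manifolds}, Anal. PDE 5 (2012).

\bibitem[BD18]{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).

\bibitem[BZ04]{BZ} N. Burq and M. Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004).

\bibitem[Coh25]{Cohen} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025).

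\bibitem[CF78]{CF} A. C\'ordoba and C. Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978).

\bibitem[DLR26]{DLR} A. Deleporte, J. Lagac\'e and M. Rouveyrol, \emph{Metric-uniform spectral inequality for the Laplacian on manifolds with bounded sectional curvature}, arXiv:2601.16176.

\bibitem[DJ18]{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).

\bibitem[DJN22]{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).

\bibitem[FGW26]{FGW} X. Fu, Y. Gong and Y. Wang, \emph{Observability and semiclassical control for Schr\"odinger equations on non-compact hyperbolic surfaces}, arXiv:2602.14316.

\bibitem[GK26]{GK} W. Green and P. Kleinhenz, \emph{Observability of Schr\"odinger equations in Euclidean space}, arXiv:2604.11695.

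\bibitem[HI77]{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977).

\bibitem[JL99]{JL} D. Jerison and G. Lebeau, \emph{Nodal sets of sums of eigenfunctions}, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999.

\bibitem[Jin18]{Jin} L. Jin, \emph{Control for Schr\"odinger equation on hyperbolic surfaces}, Math. Res. Lett. 25 (2018).

\bibitem[KM25]{KM} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem[Koo88]{Koosis} P. Koosis, \emph{The Logarithmic Integral I}, Cambridge Univ. Press, 1988.

\bibitem[Leb92]{Lebeau} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992).

\bibitem[LR95]{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).

\bibitem[Mil04]{Miller} L. Miller, \emph{How violent are fast controls for Schr\"odinger and plate vibrations?}, Arch. Ration. Mech. Anal. 172 (2004).

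\bibitem[Ral82]{Ralston} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.

\bibitem[Sha91]{Shah} N. A. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, in Group Theory from a Geometrical Viewpoint, World Scientific, 1991.

\bibitem[Sj\"o82]{Sjostrand} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

\bibitem[SSY25]{SSY} P. Su, C. Sun and X. Yuan, \emph{Quantitative observability for one-dimensional Schr\"odinger equations with potentials}, arXiv:2309.00963.

\bibitem[T\"au23]{Taufer} M. T\"aufer, \emph{Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition}, arXiv:2206.10204.

\bibitem[WZZ26]{WZZ} J. Wu, T. Zhang and R. Zhou, \emph{Robust observability for Schr\"odinger equations with singular potentials on 2D compact hyperbolic surfaces}, arXiv:2610.34287.

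\bibitem[Wun17]{Wunsch} J. Wunsch, \emph{Periodic damping gives polynomial energy decay}, Math. Res. Lett. 24 (2017).

\end{thebibliography}
\end{document}
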